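\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[text={6in,9in},centering]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathcal E}
\newcommand{\Tu}{\mathcal T}

\begin{document}

\title[The filtration equation without conditions at infinity]{The filtration equation without conditions at infinity: \\ a characterization of uniqueness in the Euclidean space \\ and on noncompact manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Solutions of the fast diffusion equation are determined by their initial data with no restriction at infinity (Herrero and Pierre), whereas solutions of the heat equation are not (Tychonoff). We determine, in dimension $n\ge3$, which equations $u_t=\Delta\phi(u)$ have the first behavior. The nonlinearity is an arbitrary increasing homeomorphism of the real line. In $\R^n$, weak solutions are unique without conditions at infinity if and only if $\phi$ is uniformly continuous and its modulus of continuity $\omega$ satisfies $\int_1^\infty\omega(s)s^{-2}\,ds<\infty$. The same criterion is valid on every complete noncompact manifold satisfying Grigor'yan's volume test, except that uniform continuity is dropped if the manifold is parabolic. When the criterion holds, the Cauchy problem is well posed in $L^1_{\loc}$. When the integral diverges, uniqueness fails on every complete noncompact manifold of dimension at least three. In particular, the threshold is not the Keller--Osserman one, and no bound on the growth of $\phi$ implies uniqueness. The counterexamples rest on an approximation theorem by global harmonic functions outside sets of small capacity.
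\end{abstract}

\maketitle

\section{Introduction}

This paper deals with the Cauchy problem for the \emph{filtration equation}
\begin{equation}\label{cauchy}
\begin{cases}
u_t=\Delta\phi(u) & \text{in } M\times(0,T)\,,\\
u=u_0 & \text{on } M\times\{0\}\,,
\end{cases}
\end{equation}
when nothing is prescribed about $u_0$ or $u$ at infinity. Throughout, $M$ is a complete, connected, noncompact Riemannian manifold of dimension $n$, with volume measure $\mu$. The function $\phi:\R\to\R$ is an arbitrary increasing homeomorphism, and $\beta:=\phi^{-1}$. Solutions may change sign. We write $r(x)$ for the distance from a fixed point and $B_R:=\{r<R\}$. Our positive results require Grigor'yan's volume test
\begin{equation}\label{vol}
\int_1^\infty\frac{R\,dR}{\log\left(2+\mu(B_R)\right)}=\infty\,.
\end{equation}
It holds in $\R^n$, in the hyperbolic space, and whenever the radial Ricci curvature is at least $-C(1+r^2)$.

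Two opposite behaviors are classical in $\R^n$. For $\phi(s)=s$, Tychonoff \cite{T} found a nonzero solution with zero datum. For $\phi(s)=|s|^{m-1}s$ with $0<m<1$, Herrero and Pierre \cite{HP} solved \eqref{cauchy} for every $u_0\in L^1_{\loc}$ and proved uniqueness of strong solutions with no growth restriction. Their nonnegative solutions have recently been shown to be strong for every such $m$ \cite{BPQ}. A theory of nonnegative solutions for power-like nonlinearities in the supercritical fast diffusion range is due to Dahlberg and Kenig \cite{DK}. For general $\phi$, the basic uniqueness theorem of Brezis and Crandall \cite{BC} concerns bounded solutions.

On manifolds, the theorem of Herrero and Pierre was extended by Bianchi and Setti \cite{BS} and then by Grillo, Muratori and Punzo \cite{GMP}, whose paper is our starting point. They allow the Ricci curvature to diverge quadratically, and reduce uniqueness to a Liouville theorem for $\Delta W\ge\alpha W^{1/m}$. For general nonlinearities, \emph{bounded} solutions are unique exactly when $M$ is stochastically complete \cite{GIM,GIMP}. Hence a hypothesis such as \eqref{vol}, which is the sharp volume condition for stochastic completeness \cite{Gri}, cannot be avoided.

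For bounded solutions the answer thus depends on $M$ alone. For unrestricted solutions it depends on $\phi$ as well, and to the best of our knowledge the admissible nonlinearities had not been identified, even in $\R^n$. We show that they are described by the modulus of continuity
$$
\omega(s):=\sup_{\ell\in\R}\left[\phi(\ell+s)-\phi(\ell)\right]\in[0,\infty]\,,\qquad s\ge0\,,
$$
through the two conditions
\begin{equation}\label{dini}
\int_1^\infty\frac{\omega(s)}{s^2}\,ds<\infty\,,
\end{equation}
\begin{equation}\label{unif}
\phi\text{ is uniformly continuous, or }M\text{ is parabolic}\,.
\end{equation}
Recall that $M$ is parabolic if its bounded subharmonic functions are constant. Our results are the following.
\begin{itemize}
\item Theorem \ref{main}: if $n\ge3$ and \eqref{vol} holds, then \eqref{dini}--\eqref{unif} are \emph{necessary and sufficient} for uniqueness.
\item Theorem \ref{well}: under \eqref{vol}--\eqref{unif}, in any dimension, the problem is \emph{well posed} in $L^1_{\loc}(M)$.
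\item Theorem \ref{non}: if $n\ge3$ and one of \eqref{dini}--\eqref{unif} fails, then some \emph{stationary} solution is not determined by its initial value, whatever the volume growth.
\end{itemize}
We do not know whether the conditions are necessary for $n\le2$.

\begin{remark}\rm
Suppose that $\phi$ is odd, and concave on $[0,\infty)$. Then $\omega(s)=2\phi(s/2)$, and the criterion says that the \emph{pressure} $\int_1^s\phi'(\sigma)\sigma^{-1}d\sigma$ stays bounded as $s\to\infty$. For $\phi'(s)=\log^{-a}(e+|s|)$ this means $a>1$. On the other hand, $\Delta W=\beta(W)$ satisfies the Keller--Osserman condition \cite{K,O} only for $a>2$. For $1<a\le2$ this elliptic equation has positive entire solutions in $\R^n$, and uniqueness holds nonetheless. So the reduction to it, which works for powers \cite{GMP} and for bounded solutions \cite{GIM}, does not reach the threshold.
\end{remark}

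\begin{remark}\rm
Without concavity, the growth of $\phi$ does not decide the matter. Take a smooth $\phi$ with $0<\phi'\le1$ and $\phi'=1$ on arbitrarily long intervals. If the intervals are sparse, $\phi$ can grow as slowly as we wish, and yet $\omega(s)=s$. Theorem \ref{non} then gives two locally bounded solutions in $\R^3$ with the same smooth datum. By parabolic regularity, both are smooth.
\end{remark}

The main difficulty is necessity. The increments that define $\omega$ occur at unrelated levels $\ell$, which a given solution has no reason to visit. We prove that a harmonic function $h$ can be made to stay near freely prescribed levels, up to errors of small measure and small capacity (Theorem \ref{approx}). The stationary solution $\beta(h)$ then acts on its perturbations as a medium that we can design. In the central case we build a channel to infinity, along which a perturbation arrives in finite time, and we surround it with absorbing walls that keep the perturbation locally bounded.

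Several ingredients have precedents. Approximation of measurable functions by harmonic ones, without control of capacity, is used in \cite{FG}. The channel is perforated in the spirit of Cioranescu and Murat \cite{CM}, and plays the role of the thin domains in Murata's linear nonuniqueness theorem \cite{Mu}. In the proof of sufficiency, integrating Kato's inequality in time comes from \cite{HP,GMP}, passing to moduli of continuity appears in \cite{GIMP}, and the final iteration is Grigor'yan's \cite[Section 9]{Gri}.

\subsection{Statements of the main results}

\begin{definition}[Weak solutions]\label{defsol}
Let $\mathcal O\subset M$ be open, $0<T<\infty$ and $u_0\in L^1_{\loc}(\mathcal O)$. A function $u$ is a weak solution in $\mathcal O\times(0,T)$ with datum $u_0$ if $u_t=\Delta\phi(u)$ in the sense of distributions and, for every open $D\Subset\mathcal O$,
$$
u\in L^1(D\times(0,T))\,,\qquad \phi(u)\in L^2(0,T;H^1(D))\,,\qquad \operatorname*{ess\,lim}_{t\to0^+}\|u(t)-u_0\|_{L^1(D)}=0\,.
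$$
We say that \emph{unconditional uniqueness} holds if, for all $T$ and $u_0$, there is at most one weak solution in $M\times(0,T)$.
\end{definition}

\begin{theorem}[Characterization of uniqueness]\label{main}
Let $n\ge3$ and let $M$ satisfy \eqref{vol}. Then unconditional uniqueness holds if and only if \eqref{dini} and \eqref{unif} hold. In particular, it holds in $\R^n$ if and only if $\phi$ is uniformly continuous and satisfies \eqref{dini}.
\end{theorem}

This is an immediate consequence of the next two theorems.

\begin{theorem}[Well-posedness]\label{well}
Let $n\ge1$ and assume \eqref{vol}, \eqref{dini} and \eqref{unif}. There is a continuous, order-preserving map $\mathcal S:L^1_{\loc}(M)\to C([0,\infty);L^1_{\loc}(M))$ such that:

\noindent (i) $\mathcal Su_0$ is a distributional solution of \eqref{cauchy};

\noindent (ii) every weak solution of \eqref{cauchy} coincides with $\mathcal Su_0$;

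\noindent (iii) if $u_0\in L^\infty_{\loc}(M)$, then $\mathcal Su_0$ is a locally bounded weak solution.
\end{theorem}

\begin{theorem}[Nonuniqueness]\label{non}
Let $n\ge3$ and $T>0$, and suppose that \eqref{dini} or \eqref{unif} fails. Then there is a harmonic function $h$ on $M$ such that \eqref{cauchy} with $u_0=\beta(h)$ has a weak solution other than $\beta(h)$. This solution can be taken locally bounded if
\begin{equation}\label{wall}
\sup_{\ell\in\R}\left[\beta(\ell+1)-\beta(\ell)\right]=\infty\,,
\end{equation}
in particular if $\liminf_{s\to+\infty}\phi(s)/s=0$.
\end{theorem}

The function $h$ is supplied by the following purely elliptic result. In it, $\Theta(x,\ell)$ is the cost of taking the value $\ell$ at $x$, and $\{\eta=1\}$ is an exceptional set of small capacity.

\begin{theorem}[Harmonic approximation]\label{approx}
Let $n\ge3$ and let $\kappa:M\to[1,\infty)$ be measurable and locally bounded. Let $\Theta:M\times\R\to[0,\infty)$ be measurable in the first variable, continuous in the second and bounded on compact sets, with $\inf_\ell\Theta(x,\ell)=0$ for a.e.~$x$. For every $\eps>0$ there are a harmonic function $h$ on $M$ and $\eta\in H^1_{\loc}(M)$, with $0\le\eta\le1$, such that
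\begin{equation}\label{eqapprox}
\int_M\kappa\left(\eta^2+|\nabla\eta|^2\right)d\mu+\int_{\{\eta<1\}}\Theta(x,h(x))\,d\mu\le\eps\,.
\end{equation}
\end{theorem}

\subsection{Plan of the paper}
Section \ref{local} collects the local theory. In Section \ref{sectwell} we prove estimates of Herrero--Pierre type under \eqref{dini} and deduce Theorem \ref{well}. Section \ref{ell} contains the proof of Theorem \ref{approx} and the construction of the channel. Theorem \ref{non} is proved in Section \ref{sectnon}.

\section{Local comparison, energy estimates and compactness}\label{local}

We fix an exhaustion $D_1\Subset D_2\Subset\cdots$ of $M$ by smooth, connected, precompact domains. After filling in holes, we may assume that no component of $M\setminus\overline D_k$ is precompact. We put $D_0:=\emptyset$ and $A_k:=D_k\setminus\overline D_{k-1}$. The symbols $d\mu$ and $dt$ are usually omitted.

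We recall that a nonnegative subharmonic function in $L^1_{\loc}$ is locally bounded in terms of its local $L^1$ norms (see e.g.~\cite[Proposition 4.1]{GMP}), and hence belongs to $H^1_{\loc}$.

\subsection{Kato's inequality}

\begin{lemma}\label{kato}
Let $u,\tilde u$ be weak solutions in $\mathcal O\times(0,T)$. Let $w$ and $z$ be the absolute values, or the positive parts, of $u-\tilde u$ and $\phi(u)-\phi(\tilde u)$. Then $w_t\le\Delta z$ in distributions. Consequently $W(t):=\int_0^tz$ satisfies
\begin{equation}\label{katoint}
\Delta W(t)\ge w(t)-w(0)\quad\text{in }\mathcal D'(\mathcal O)\,,\qquad\text{for a.e.~}t\,.
\end{equation}
\end{lemma}

\begin{proof}
We double the time variable, as in \cite{Otto,Ca}. Put $v:=\phi(u)$, $\tilde v:=\phi(\tilde u)$ and $S(s):=\tanh(s/\delta)$. For $g\in H^1_{\loc}$ with $\beta(g)\in L^1_{\loc}$, the function $\Phi(u):=\int_{\beta(g)}^uS(\phi(s)-g)\,ds$ is convex in $u$. Let $\xi\ge0$ be a test function. We test the identity $u(t)-u(t-\tau)=\Delta\int_{t-\tau}^tv$ with $S(v(t)-g)\,\xi(t)$, use convexity, divide by $\tau$ and let $\tau\to0$. This gives
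$$
-\iint\Phi(u)\,\xi_t+\iint\nabla v\cdot\nabla\left(S(v-g)\,\xi\right)\le0\,.
$$
Choose $g=\tilde v(t')$, integrate in $t'$, and add the inequality obtained by exchanging the two solutions. The term containing $S'$ is nonnegative. Dropping it and letting $\delta\to0$, we get
$$
(\partial_t+\partial_{t'})\,|u(t)-\tilde u(t')|\le\Delta|v(t)-\tilde v(t')|\,.
$$
Test functions concentrating on $t=t'$ give the claim for absolute values. For positive parts, use $2s^+=|s|+s$.
\end{proof}

The \emph{comparison principle} follows. If $D$ is precompact, $u_0\le\tilde u_0$ in $D$ and $(\phi(u)-\phi(\tilde u))^+\in L^2(0,T;H^1_0(D))$, then $W(t)\ge0$ is subharmonic and lies in $H^1_0(D)$. Hence it vanishes, and $u\le\tilde u$.

\subsection{Dirichlet problems around a stationary solution}

Let $D$ be a smooth precompact domain and $u_0\in L^\infty(D)$. Let $g$ be the sum of a function in $H^1(D)\cap L^\infty(D)$ and a smooth function on $\overline D\times[0,T]$. By the standard variational theory \cite{AL,Otto} (see also \cite[Chapter 5]{V}), which is unaffected by the metric, there is a bounded weak solution $u\in C([0,T];L^1(D))$ with datum $u_0$ and $\phi(u)-g\in L^2(0,T;H^1_0(D))$. We call it the \emph{Dirichlet solution with boundary value} $g$.

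Given a harmonic function $h$ on $M$, we set
$$
\beta_h(s):=\beta(h+s)-\beta(h)\,,\qquad \E(z,\zeta):=\int_\zeta^z\left[\beta_h(z)-\beta_h(s)\right]ds\ge0\,.
$$
Both quantities also depend on $x$. The function $z:=\phi(u)-h$ solves $\partial_t\beta_h(z)=\Delta z$. If $g=h+\zeta$, testing with $z-\zeta$ and using the chain rule of \cite{AL} yields
\begin{equation}\label{energy}
\left[\int_D\E(z,\zeta)\right]_0^t+\int_0^t\!\int_D\nabla z\cdot\nabla(z-\zeta)=-\int_0^t\!\int_D\zeta_t\left[\beta_h(z)-\beta_h(\zeta)\right].
\end{equation}
Testing with $z\xi^2$, where $\xi\in C^\infty_c(D)$, yields
\begin{equation}\label{locenergy}
\left[\int_D\E(z,0)\,\xi^2\right]_0^t+\frac12\int_0^t\!\int_D|\nabla z|^2\xi^2\le2\int_0^t\!\int_Dz^2|\nabla\xi|^2\,.
\end{equation}

\begin{lemma}\label{compact}
Let $u_k$ be Dirichlet solutions in $D_k\times(0,1)$ with datum $\beta(h)$. Suppose that $z_k:=\phi(u_k)-h$ is bounded in $L^2(D\times(0,1))$ for every $D\Subset M$. Then there is a weak solution $u$ in $M\times(0,1)$ with datum $\beta(h)$ such that, along a subsequence, $z_k\to\phi(u)-h$ a.e.~and weakly in $L^2(0,1;H^1(D))$ for every $D\Subset M$.
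\end{lemma}

\begin{proof}
By \eqref{locenergy}, $z_k$ is bounded in $L^2(0,1;H^1(D))$ and $\E(z_k,0)$ is bounded in $L^\infty(0,1;L^1(D))$. Where $\pm z_k\ge L>0$ we have $\E(z_k,0)\ge L\left(|\beta_h(z_k)|-|\beta_h(\pm L)|\right)$, so $u_k$ is locally equi-integrable. The equation gives
$$
\int_0^{1-\tau}\!\int_M\left[u_k(t+\tau)-u_k(t)\right]\left[z_k(t+\tau)-z_k(t)\right]\xi^2\le C_\xi\,\tau\,.
$$
Since $\beta$ is continuous and strictly increasing, $z_k(\cdot+\tau)-z_k\to0$ as $\tau\to0$, locally in measure and uniformly in $k$. By the $L^2$ bound the same holds in $L^1$. The Riesz--Kolmogorov theorem gives a subsequence converging a.e., and we can pass to the limit in the equation. Finally, \eqref{katoint} with $\tilde u=\beta(h)$ gives $\int|u_k(t)-\beta(h)|\,\xi^2\le C_\xi\sqrt t$, so the datum is attained.
\end{proof}

\section{Herrero--Pierre estimates and proof of the well-posedness result}\label{sectwell}

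In this section we assume \eqref{dini}. Then $\omega$ is finite, nondecreasing and subadditive, so that
\begin{equation}\label{subadd}
\omega(w)\le\omega(s)\left(1+\frac ws\right)\qquad\forall w\ge0\,,\ s>0\,.
\end{equation}

\subsection{A cut-off profile and the local estimate}

For $\sigma\ge0$, define
$$
a(\sigma):=2e^\sigma\int_{e^\sigma}^\infty\frac{\omega(s)}{s^3}\,ds\ \ge\ e^{-\sigma}\omega(e^\sigma)\ \ge\ e^{-\sigma}\omega(1)\,.
$$
By \eqref{dini}, $P_0:=\int_0^\infty a\,d\sigma$ is finite. Moreover $a'=a-2e^{-\sigma}\omega(e^\sigma)$ a.e., so $|a'|\le a$. Thus $a$ is bounded and tends to zero, and in particular $\omega(s)=o(s)$ as $s\to\infty$.

For $y\in(0,P_0]$, define $\sigma(y)$ by $\int_{\sigma(y)}^\infty a\,d\sigma=y$. Put $F(y):=e^{-3\sigma(y)}$, and $F(y):=0$ for $y\le0$. Writing $a$ for $a(\sigma(y))$, we have $\sigma'=-1/a$, whence
\begin{equation}\label{profile}
F'=\frac{3F}a\,,\qquad 0\le F''\le\frac{12F}{a^2}\,,\qquad \left(\frac{F^2}a\right)'\ge\frac{5F^2}{a^2}\,.
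\end{equation}
Since $F/a^2\le Ce^{-\sigma}$, the function $F$ is $C^{1,1}$ across $y=0$.

\begin{proposition}\label{hp}
Let $D\Subset D'\Subset\mathcal O$ be open, and let $w$ be as in Lemma \ref{kato}. Then, for a.e.~$t\in(0,T)$,
$$
\int_Dw(t)\le C\left(1+\int_{D'}w(0)\right),\qquad C=C(\omega,D,D',T)\,.
$$
\end{proposition}

\begin{proof}
Take $\theta\in C^\infty_c(D')$ with $0\le\theta\le1$ and $\theta=1$ on $D$. Put $\psi:=F\left(P\theta-\frac{Pt}{2T}\right)$, with $0<P\le P_0$. If $P$ is small, then $a$ is small where $\psi>0$, and \eqref{profile} gives
$$
\psi_t=-\frac{3P}{2T}\,\frac\psi a\,,\qquad \Delta\psi\le3P\left(4P|\nabla\theta|^2+a|\Delta\theta|\right)\frac\psi{a^2}\le\frac{3P}{2T}\,\frac\psi{a^2}\,.
$$
By \eqref{subadd} with $s=e^\sigma$, we have $z\le\omega(w)\le a\,(w+e^\sigma)$. Hence
$$
w\psi_t+z\Delta\psi\le\frac{3P}{2T}\,\frac{e^\sigma\psi}a\le C\,.
$$
It remains to test $w_t\le\Delta z$ with $\psi$, and to note that $\psi\ge F(P/2)$ on $D\times[0,T]$.
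\end{proof}

\subsection{A parabolic Liouville theorem}

For $z\ge0$, set
$$
\Lambda(z):=\sup_{s>0}\,s\left(\frac z{\omega(s)}-1\right)^+.
$$
This function is convex and lower semicontinuous. By \eqref{subadd}, $z\le\omega(w)$ implies $\Lambda(z)\le w$.

\begin{proposition}\label{liouville}
Assume also \eqref{vol} and \eqref{unif}. There is $T_0=T_0(\omega)>0$ with the following property. Let $T\le T_0$, and let $z\ge0$ belong to $L^1(D\times(0,T))$ for all $D\Subset M$. If $W(t):=\int_0^tz$ satisfies $\Delta W(t)\ge\Lambda(z(t))$ for a.e.~$t$, then $W(t)$ is constant on $M$ for every $t$.
\end{proposition}

\begin{proof}
Put $w:=\Lambda(z)$, so that $z\le\omega(s)(1+w/s)$ for every $s>0$. Each $W(t)$ is subharmonic, and $0\le W(t)\le W(T)$ is locally bounded. Let $U:=(W(t)-c)^+$, with $c\ge0$, and let $\psi$ be Lipschitz with compact support. Testing with $U\psi^2$ gives
\begin{equation}\label{cacc}
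\int_Mw\,U\psi^2\le\int_MU^2|\nabla\psi|^2\,.
\end{equation}

\emph{Step 1: a universal bound.} Let $\lambda:=4P_0^2+1$ and $T_0:=P_0/(2\lambda)$. Take
$$
\psi:=F(P_0\theta-\lambda t)\,,\qquad\theta:=\min\{(R+1-r)^+,1\}\,.
$$
We use $z/a\le w+e^\sigma$, then \eqref{cacc} with $c=0$, and \eqref{profile}. The result is
$$
\frac12\frac d{dt}\int_M\frac{\psi^2}aW^2\le\int_M\psi^2\left[e^\sigma W+\left(9P_0^2-\frac52\lambda\right)\frac{W^2}{a^2}\right]\le\frac14\int_M\psi^2e^{2\sigma}a^2\le C\mu(B_{R+1})\,.
$$
On $B_R\times[0,T_0]$ the weight $\psi^2/a$ has a positive lower bound independent of $R$. Therefore
\begin{equation}\label{universal}
\int_{B_R}W(t)^2\le C\mu(B_{R+1})\qquad\forall R>0\,.
\end{equation}

\emph{Step 2: iteration.} Fix $s>0$, and put $A:=\omega(s)/s$ and $U:=(W-\omega(s)t)^+$. Then $UU_t\le A\,wU$. Let $R\ge1$ and $[t_1,t_1+\tau]\subset[0,T]$. On this interval take $\psi:=\chi e^\xi$, where
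$$
\chi:=\min\{(3-r/R)^+,1\}\,,\qquad\xi:=-\frac{[(r-R)^+]^2}{8A\,(t_1+2\tau-t)}\,.
$$
Since $\xi_t+2A|\nabla\xi|^2\le0$, inequalities \eqref{cacc} and \eqref{universal} give
$$
\frac d{dt}\int_MU^2\psi^2\le4A\int_MU^2e^{2\xi}|\nabla\chi|^2\le\frac C{R^2}\,e^{-R^2/(8A\tau)}\,\mu(B_{4R})\,.
$$
Hence
$$
\int_{B_R}U(t_1+\tau)^2\le\int_{B_{3R}}U(t_1)^2+\frac C{R^2}\qquad\text{if }\ \tau\le\tau(R):=\frac{R^2}{8A\log(2+\mu(B_{4R}))}\,.
$$
By \eqref{vol}, $\sum_j\tau(3^jR)=\infty$. Starting from any $t$, we therefore reach time zero in finitely many steps, and obtain $\int_{B_R}U(t)^2\le CR^{-2}$. Letting $R\to\infty$ gives $U=0$.

Thus $W\le\omega(s)\,t$ for every $s>0$. If $\phi$ is uniformly continuous, we let $s\to0$ and get $W=0$. If $M$ is parabolic, the bounded subharmonic function $W(t)$ is constant.
\end{proof}

\begin{proof}[Proof of Theorem \ref{well}]
\emph{Stability.} Let $u_k,\tilde u_k$ be weak solutions in $D_k\times(0,T)$, and suppose that the difference of their data tends to zero in $L^1_{\loc}(M)$. We claim that $w_k:=|u_k-\tilde u_k|\to0$ in $L^\infty(0,T;L^1(D))$ for every $D\Subset M$.

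By Proposition \ref{hp}, $w_k$ is bounded in these spaces. Since $\omega(s)=o(s)$, the functions $z_k:=|\phi(u_k)-\phi(\tilde u_k)|$ are locally equi-integrable. So every subsequence has a further subsequence along which $z_k$ converges weakly in $L^1(D\times(0,T))$, for all $D$, to some $z$. For $0\le\xi\in C^\infty_c(M)$, \eqref{katoint} gives
$$
\int_M\Lambda(z_k(t))\,\xi\le\int_Mw_k(t)\,\xi\le\int_Mw_k(0)\,\xi+\int_0^t\!\int_Mz_k\,\Delta\xi\,.
$$
The right-hand side converges, uniformly in $t$, to $\int_MW(t)\Delta\xi$, where $W(t):=\int_0^tz$. Weak lower semicontinuity yields $\Delta W\ge\Lambda(z)$. By Proposition \ref{liouville}, the limit of the right-hand side vanishes for $t\le T_0$. This proves the claim up to time $T_0$. If $T>T_0$, we restart from a common Lebesgue time of the $w_k$ in $(T_0/2,T_0)$, and repeat finitely many times.

\emph{Proof of (i) and (ii).} Let $u_k$ be the Dirichlet solution in $D_k$ with boundary value zero, whose datum is $u_0$ truncated at $\pm k$. By stability, $u_k$ is a Cauchy sequence in $C([0,T];L^1(D))$ for all $T$ and $D$. Call its limit $\mathcal Su_0$. Since $|\phi(s)|\le C(1+|s|)$, it is a distributional solution. Stability also gives (ii) and, by a diagonal argument, the continuity of $\mathcal S$. Order is preserved by comparison.

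\emph{Proof of (iii).} Suppose that $u_0\le N$ in $D_j$, and let $k>j$. Let $\overline u$ be the Dirichlet solution in $D_j\times(0,2T)$ with datum $N$ and a constant boundary value exceeding $\phi(N)$ and $\sup\phi(u_k)$. By comparison, $\overline u\ge\max\{u_k,N\}$, and $\overline u$ is nondecreasing in time. Hence, for $t\le T$,
$$
T\left[\phi(u_k(t))-\phi(N)\right]\le\int_0^{2T}\left[\phi(\overline u)-\phi(N)\right]dt\,.
$$
The right-hand side is nonnegative and subharmonic. By Proposition \ref{hp} and \eqref{subadd}, it is bounded in $L^1_{\loc}(D_j)$ independently of $k$, hence also in $L^\infty_{\loc}(D_j)$. The lower bound is symmetric. Finally, \eqref{locenergy} with $h=0$ bounds $\nabla\phi(u_k)$ locally in $L^2$.
\end{proof}

\begin{remark}\rm
The uniqueness argument uses only Kato's inequality. It therefore applies also to two strong solutions, in the sense of \cite{HP,GMP}, whose difference tends to zero in $L^1_{\loc}(M)$ as $t\to0^+$.
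\end{remark}

\section{Harmonic approximation and construction of the channel}\label{ell}

Both constructions replace a smooth density by point masses. Let $D$ be a smooth precompact domain, with Dirichlet Green operator $G$, and let $\rho\in C^\infty_c(D)$. Split $\operatorname{supp}\rho$ into finitely many sets of diameter less than $1/j$, and concentrate the integral of $\rho$ over each set at one of its points. We call the resulting measures $\nu_j$ the \emph{discretizations} of $\rho$.

\begin{lemma}\label{disc}
We have $G\nu_j\to G\rho$ in $W^{1,1}(D)$ and in $C^1_{\loc}(D\setminus\operatorname{supp}\rho)$. For $L>0$, the function $\min\{|G\nu_j|,L\}$ belongs to $H^1_0(D)$ and has Dirichlet integral at most $L\|\rho\|_1$. If $\rho\ge0$, then $(G\rho-G\nu_j)^+\to0$ locally uniformly in $D$.
\end{lemma}

\begin{proof}
The kernel is smooth off the diagonal, and $y\mapsto G(\cdot,y)$ is continuous into $W^{1,1}(D)$. This gives the first claim. For the second, mollify $\nu_j$ and test the equation with the truncation of the solution at $\pm L$. For the third, let $G_N$ have the continuous kernel $\min\{G,N\}$. Then $G\nu_j\ge G_N\nu_j$. Moreover, $G_N\nu_j\to G_N\rho$ as $j\to\infty$ and $G_N\rho\to G\rho$ as $N\to\infty$, both locally uniformly.
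\end{proof}

\subsection{Approximation outside sets of small capacity}

We use the Runge theorem of Lax and Malgrange \cite{Lax,Mal}: \emph{if $K\subset M$ is compact and $M\setminus K$ has no precompact component, then every function harmonic near $K$ is a uniform limit on $K$ of functions harmonic on $M$.}

\begin{proof}[Proof of Theorem \ref{approx}]
Write $\mathcal N(\eta)$ for the first integral in \eqref{eqapprox}, and put $\eps_k:=2^{-k-1}\eps$ and $h_0:=0$. We construct harmonic functions $h_k$ on $M$ and compactly supported $\eta_k\in H^1(M)$, with $0\le\eta_k\le1$, such that
\begin{equation}\label{induct}
\mathcal N(\eta_k)<\eps_k\,,\qquad\int_{A_k\cap\{\eta_k<1\}}\Theta(x,h_k)<\eps_k\,,\qquad |h_k-h_{k-1}|<\delta_k\ \text{ on }\overline D_{k-1}\,.
\end{equation}
Here $\delta_k>0$ can be prescribed after step $k-1$. If the $\delta_k$ decrease fast enough, $h_k$ converges locally uniformly to a harmonic function $h$, and by dominated convergence the middle inequalities persist with $h$ in place of $h_k$. Then $\eta:=\sup_k\eta_k$ satisfies $\mathcal N(\eta)\le\sum_k\eps_k$, and \eqref{eqapprox} follows. It remains to carry out step $k$.

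\emph{A smooth target.} The minimum of $\Theta(x,\cdot)$ over the first $N$ rational numbers decreases to zero as $N\to\infty$. Hence some simple function $g$ satisfies $\int_{A_k}\Theta(x,g)<\eps_k$. Approximating it boundedly and a.e.~on $A_k$, we may assume instead that $g\in C^\infty_c(D_{k+1})$ and that $g=h_{k-1}$ near $\overline D_{k-1}$.

\emph{Poles.} In $D_{k+1}$ we have $g=G\rho$, where $\rho:=-\Delta g$ vanishes near $\overline D_{k-1}$. With $\nu_j$ the discretizations of $\rho$, put
$$
g_j:=G\nu_j\,,\qquad\theta_j:=\min\{|g_j|/L,1\}\,,
$$
and extend $\theta_j$ by zero. By Lemma \ref{disc} and Poincar\'e's inequality, $\mathcal N(\theta_j)\le C/L$ with $C$ independent of $j$. Fix $L>\sup|g|$ such that $C/L<\eps_k/2$. Now $g_j\to g$ in measure, and $|g_j|<L$ on $A_k\cap\{\theta_j<1\}$. We can thus fix $j$ so large that
$$
\int_{A_k\cap\{\theta_j<1\}}\Theta(x,g_j)<\eps_k\,,\qquad|g_j-h_{k-1}|<\delta_k\ \text{ on }\overline D_{k-1}\,.
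$$

\emph{Removing the poles.} Join each of the finitely many poles of $g_j$ to $M\setminus\overline D_{k+1}$ by a smooth compact arc in $M\setminus\overline D_{k-1}$. Since $n\ge3$, these arcs have zero capacity. So there is a compactly supported Lipschitz function $\theta$, equal to $1$ near the arcs, with $0\le\theta\le1$ and $\mathcal N(\theta)<\eps_k/2$.

Choose a connected open neighborhood of each arc inside $\{\theta=1\}\setminus\overline D_{k-1}$, and remove these neighborhoods from $\overline D_k$. The remaining compact set $K$ contains $\overline D_{k-1}$ and $A_k\cap\{\theta<1\}$. Its complement has no precompact component, and $g_j$ is harmonic near $K$. Let $h_k$ be a sufficiently close Runge approximation of $g_j$ on $K$, and put $\eta_k:=\max\{\theta_j,\theta\}$. Then \eqref{induct} holds.
\end{proof}

\subsection{A perforated channel}

The smallest increment of $\beta$ over an interval of length $s\ge0$ is
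$$
\gamma(s):=\inf_{\ell\in\R}\left[\beta(\ell+s)-\beta(\ell)\right].
$$
This function is nondecreasing and superadditive. Moreover, $\gamma(s)<\sigma$ if and only if $s<\omega(\sigma)$. By Tonelli's theorem,
\begin{equation}\label{tonelli}
\int_1^\infty\frac{\omega(\sigma)}{\sigma^2}\,d\sigma=\int_0^\infty\frac{ds}{\max\{1,\gamma(s)\}}\,.
\end{equation}

\begin{proposition}\label{channel}
Let $n\ge3$ and suppose that \eqref{dini} fails. There are balls $B',B''\subset M$ and a smooth function $\Psi$ on $[0,\infty)$, with $0\le\Psi(s)\le s/2$, having the following property. For every $\eps>0$ there is $H\in C^\infty(M)$, with $H\ge1/2$, which is harmonic in $\Omega:=\{H>1\}$ and such that $H_0:=(H-1)^+$ satisfies
$$
\int_{B'}H_0\ge\mu(B')\,,\qquad H_0=0\ \text{ in }B''\,,\qquad\int_\Omega H_0\left[\gamma(H_0)+\Delta\Psi(H_0)\right]^+\le\eps\,.
$$
\end{proposition}

\begin{proof}
\emph{Step 1: the function $\Psi$.} For $\tau\ge0$, superadditivity gives
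$$
b_0(\tau):=1+\sup_{1\le s\le e^\tau}\frac{\gamma(s)}s\le1+2e^{-\tau}\gamma(e^\tau)\,.
$$
Either $\gamma\equiv0$, or $\gamma(s)\ge cs$ for large $s$. In both cases \eqref{tonelli} implies $\int_0^\infty d\tau/b_0=\infty$. Average $b_0$ over $(\tau,\tau+1)$ with a smooth kernel. We obtain a smooth nondecreasing $b\ge b_0$ such that $p(\tau):=1+\int_0^\tau d\tau'/b$ tends to infinity. In particular,
\begin{equation}\label{osgood}
\int_0^\infty\frac{d\tau}{b\,p}=\int_0^\infty\frac{p'}p\,d\tau=\infty\,.
\end{equation}
Define
$$
\Psi(s):=\int_0^s\frac{ds'}{2\,p(\log(1+s'))}\,,\qquad\Gamma(s):=(1+s)\,b(\log(1+s))\ge\gamma(s)\,.
$$
Then $-\Psi''(s)=1/\left(2(1+s)\,b\,p^2\right)$, where $b$ and $p$ are evaluated at $\log(1+s)$.

\emph{Step 2: a steep subharmonic function.} A thin tubular neighborhood of a geodesic ray gives a proper smooth embedding in $M$ of $\{(s,y)\in\R\times\R^{n-1}:s\ge0,\ |y|\le1\}$. Let $\Tu$ be its interior, and put $q:=1-|y|^2$. Given a smooth nondecreasing function $A\ge1$, solve
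$$
\lambda'(s)=A(s)\,b(\lambda)\,p(\lambda)\,,\qquad\lambda(0)=0\,.
$$
By \eqref{osgood}, $\lambda$ exists for all $s\ge0$. It is convex, and $\lambda'\ge A$. Set $Y:=\exp(\lambda(s)-1/q)$. For a locally bounded function $C(s)$, depending only on the metric in these coordinates,
$$
|\nabla\log Y|^2\ge\frac{(\lambda')^2+|y|^2q^{-4}}{C(s)}\,,\qquad\Delta\log Y\ge-C(s)\left(\lambda'+q^{-3}\right).
$$
The quantity $|y|^2q^{-4}/C(s)-C(s)\,q^{-3}$ is bounded below in $y$, locally uniformly in $s$. Also, $\log Y\le\lambda$. Hence we can choose $A$ so large that
$$
\Delta Y>0\ \text{ in }\Tu\,,\qquad|\nabla Y|\ge2Y\,b(\log Y)\,p(\log Y)\ \text{ in }\{Y\ge1\}\,.
$$
For functions $f$ on $\Tu$, put
$$
\mathcal J(f):=\int_{\{f>0\}}f\left[\Gamma(f)+\Psi''(f)\,|\nabla f|^2\right]^+.
$$
The gradient bound shows that $f_0:=Y-1$ satisfies $\mathcal J(f_0)=0$. We fix balls $B'\Subset\{Y>3\}$ and $B''\Subset\{Y<2/5\}$.

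\emph{Step 3: perforation.} Let $\Tu_1\Subset\Tu_2\Subset\cdots$ be smooth domains exhausting $\Tu$, and let $\Tu_0:=\emptyset$. We construct functions $f_k$ such that:
\begin{enumerate}
\item $f_k=f_0$ outside a compact subset of $\Tu_{k+2}$, and $\mathcal J(f_k)<\eps$;
\item $\Delta f_k$ is a finite sum of positive point masses plus a smooth function $\rho_k\ge0$ that vanishes in $\Tu_k$;
\item $f_{k+1}-f_k$ is harmonic in $\Tu_k$, is at most $2^{-k}/20$, and has $W^{1,1}$ norm at most $2^{-k-1}\mu(B')$.
\end{enumerate}
Given $f_k$, take cut-off functions $\chi\in C^\infty_c(\Tu_{k+2})$, equal to $1$ on $\Tu_{k+1}$, and $\tilde\chi\in C^\infty_c(\Tu_{k+3})$, equal to $1$ near $\overline\Tu_{k+2}$. Let $G$ be the Green operator of $\Tu_{k+3}$, let $\nu_j$ be the discretizations of $\chi\rho_k$, and put
$$
e_j:=G(\chi\rho_k)-G\nu_j\,,\qquad f_{k+1}:=f_k+\tilde\chi\,e_j\,.
$$
The new point masses are $\nu_j$, and
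$$
\rho_{k+1}=(1-\chi)\rho_k+2\nabla\tilde\chi\cdot\nabla e_j+e_j\Delta\tilde\chi\,.
$$
The last two terms tend to zero uniformly as $j\to\infty$. They are supported in a compact set on which $(1-\chi)\rho_k=\Delta Y>0$. Hence (2) holds for large $j$, and so does (3), by Lemma \ref{disc}. The integrand of $\mathcal J(f)$ is a continuous function of $(f,\nabla f)$, bounded by $f^+\Gamma(f^+)$. By dominated convergence on $\operatorname{supp}\tilde\chi$, we get $\mathcal J(f_{k+1})\to\mathcal J(f_k)$ as $j\to\infty$. This gives (1).

The functions $f_k$ and their gradients converge a.e.~and in $L^1_{\loc}(\Tu)$. The Laplacian of the limit $f$ is a locally finite sum of positive point masses. Thus $f$ is harmonic outside a discrete set, at whose points it tends to $-\infty$. By (3) and Fatou's lemma,
$$
f\le Y-\tfrac9{10}\,,\qquad\int_{B'}f\ge\mu(B')\,,\qquad\mathcal J(f)\le\eps\,.
$$
In particular $\{f\ge-1/2\}\subset\{Y\ge2/5\}$. The latter set is closed in $M$, because $Y\le1/e$ on $\partial\Tu$.

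Let $\Phi$ be smooth and nondecreasing, with $\Phi(s)=1/2$ for $s\le-1/2$ and $\Phi(s)=1+s$ for $s\ge-1/4$. Define $H:=\Phi(f)$ in $\Tu$ and $H:=1/2$ elsewhere. Then $H$ is smooth and $H_0=f^+$. Since $\Delta\Psi(H_0)=\Psi''(f)|\nabla f|^2$ in $\Omega$, all the claims follow.
\end{proof}

\section{Proof of the nonuniqueness result}\label{sectnon}

Replacing $\phi$ by $T\phi$, we may assume that $T=1$. If \eqref{dini} or \eqref{unif} fails, at least one of the following cases occurs:
\begin{itemize}
\item[(A)] \eqref{dini} fails and \eqref{wall} holds;
\item[(B)] $\omega(s)=\infty$ for all $s>0$;
\item[(C)] $\omega(0^+)>0$ and $M$ is not parabolic;
\item[(D)] $\omega$ is finite and \eqref{wall} fails.
\end{itemize}
Case (A) contains the sublinear nonlinearities that violate \eqref{dini}, case (B) the porous medium equation, and case (D) the heat equation. In each case we choose $h$ and apply Lemma \ref{compact} to suitable Dirichlet solutions $u_k$ in $D_k$ with datum $\beta(h)$. As before, $z_k:=\phi(u_k)-h$. If \eqref{wall} holds we are in case (A) or (C), and there the limit will be locally bounded.

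\subsection{A channel with absorbing walls}

\begin{proof}[Proof of Theorem \ref{non} in case (A)]
Let $\eps>0$, and let $H$ be given by Proposition \ref{channel}. Define
$$
\Theta(x,\ell):=
\begin{cases}
H_0\left[\beta(\ell+H_0)-\beta(\ell)-\gamma(H_0)\right] & \text{if }x\in\Omega\,,\\
\left[2\Delta H-\beta(\ell+H)+\beta(\ell)\right]^+ & \text{if }x\notin\Omega\,.
\end{cases}
$$
In $\Omega$, we have $\inf_\ell\Theta=0$ by the definition of $\gamma$. Outside $\Omega$ the same is true, because $H\ge1/2$ and, by \eqref{wall}, the increments $\beta(\ell+1/2)-\beta(\ell)$ are unbounded. Apply Theorem \ref{approx} with $\kappa:=1+2H^2+2|\nabla H|^2+2|\Delta H|$. Since $\Delta H=0$ in $\Omega$, we obtain $h$ and $\eta$ such that
\begin{equation}\label{absorb}
\int_M\left[2\Delta H-\beta_h(H)\right]^+\le\eps\,,
\end{equation}
\begin{equation}\label{transmit}
\|\eta H\|_{H^1(M)}^2\le\eps\,,\qquad\int_{\Omega\cap\{\eta<1\}}H_0\left[\beta_h(H_0)+\Delta\Psi(H_0)\right]^+\le2\eps\,.
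\end{equation}
Let $u_k$ be the Dirichlet solution in $D_k\times(0,2)$ with boundary value $h+H$. By comparison, $z_k$ is nonnegative and nondecreasing in time.

\emph{Upper bound.} The function $W:=\int_0^2z_k\,dt$ satisfies
$$
\Delta W=\beta_h(z_k(2))\ge\beta_h(W/2)\ge0\,,\qquad W-2H\in H^1_0(D_k)\,.
$$
Put $Z:=(W-2H)^+$ and $Z_\lambda:=\min\{Z,\lambda\}$ for $\lambda>0$. Testing with $Z_\lambda$ and using \eqref{absorb}, we get
\begin{equation}\label{trunc}
\int_{D_k}|\nabla Z_\lambda|^2+\int_{D_k}\left[\beta_h(H+Z/2)-\beta_h(H)\right]Z_\lambda\le\lambda\eps\,.
\end{equation}
Fix $j$ and let $k\ge j$. As $\lambda\to\infty$, we have $\beta_h(H+\lambda/2)-\beta_h(H)\to\infty$ uniformly on $D_j$. Hence the second term in \eqref{trunc} provides $\lambda_0$, independent of $k$, such that $Z\le\lambda_0$ on at least half of $D_j$. The Sobolev--Poincar\'e inequality, applied to $(Z_\lambda-\lambda_0)^+$, then gives
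$$
(\lambda-\lambda_0)^2\,\mu\left(D_j\cap\{Z>\lambda\}\right)^{\frac{n-2}n}\le C\lambda\qquad\forall\lambda>\lambda_0\,.
$$
So this measure is $O(\lambda^{-n/(n-2)})$, and $W$ is bounded in $L^1(D_j)$ independently of $k$. Since $W$ is subharmonic, it is locally bounded independently of $k$. For $t\le1$, monotonicity gives $0\le z_k(t)\le W$. Lemma \ref{compact} thus yields a locally bounded weak solution $u$ with datum $\beta(h)$.

\emph{Lower bound.} In $\Omega$, the function $\beta(h+H_0)$ is a stationary solution. By \eqref{katoint},
$$
U:=\int_0^1(H_0-z_k)^+\,dt\qquad\text{satisfies}\qquad-\Delta U\le\beta_h(H_0)\ \text{ in }\Omega\cap D_k\,.
$$
Moreover $U\in H^1_0(D_k)$ and $0\le U\le H_0$, where $H_0$ is continuous and vanishes outside $\Omega$. Therefore
$$
V:=\left(U-\Psi(H_0)-\eta H\right)^+
$$
belongs to $H^1_0(\Omega\cap D_k)$, is at most $H_0$, and vanishes on $\{\eta=1\}$. Testing with $V$ and using \eqref{transmit}, we find
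$$
\int|\nabla V|^2+\int\nabla(\eta H)\cdot\nabla V\le\int_{\Omega\cap D_k}\left[\beta_h(H_0)+\Delta\Psi(H_0)\right]V\le2\eps\,.
$$
Hence $\int|\nabla V|^2\le5\eps$. Since $V=0$ in $B''$, Poincar\'e's inequality on a fixed $D_j\supset B'\cup B''$ gives $\int_{B'}V\le C\sqrt\eps$, with $C$ independent of $\eps$ and of $k\ge j$. Finally,
$$
\int_0^1z_k\,dt\ge H_0-U\ge\frac{H_0}2-\eta H-V\,,
$$
so that
$$
\int_0^1\!\int_{B'}z_k\ge\frac{\mu(B')}2-C\sqrt\eps\,.
$$
For small $\eps$ the right-hand side is positive, and therefore $u\not\equiv\beta(h)$.
\end{proof}

\subsection{Perturbations with small energy}

In the remaining cases, $u_k$ has boundary value $h+\zeta$ for a suitable function $\zeta$. Given a small $\eps>0$, we will choose $h$ and $\zeta$ so that
\begin{equation}\label{small}
X_k:=\sup_{0\le t\le1}\int_{D_k}\E(z_k,\zeta)+\int_0^1\!\int_{D_k}|\nabla(z_k-\zeta)|^2\le5\eps\qquad\forall k\,.
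\end{equation}
This suffices to apply Lemma \ref{compact}. Indeed, $\zeta$ will be locally bounded, so $\E(s,\zeta)\to\infty$ as $|s|\to\infty$, uniformly on $D_j\times[0,1]$. Hence, at each time, $|z_k-\zeta|\le C_j$ on half of $D_j$. Poincar\'e's inequality then bounds $z_k$ in $L^2(D_j\times(0,1))$.

\begin{proof}[Proof of Theorem \ref{non} in cases (B) and (C)]
In case (B) we have $\gamma\equiv0$. We let $g$ be a nonconstant harmonic function on $M$, which exists by the Runge theorem. In case (C) we let $g$ be a constant in $(0,\omega(0^+))$. In both cases $\gamma(|g|)\equiv0$. So Theorem \ref{approx} applies with
$$
\Theta(x,\ell):=g\left[\beta(\ell+g)-\beta(\ell)\right],\qquad\kappa:=1+2g^2+2|\nabla g|^2\,.
$$
Take $\zeta:=(1-\eta)g$. Then $\|g-\zeta\|_{H^1(M)}^2\le\eps$, and
$$
\int_M\E(0,\zeta)\le\int_M\zeta\,\beta_h(\zeta)\le\int_{\{\eta<1\}}\Theta(x,h)\le\eps\,.
$$
Since $g$ is harmonic, $\int_{D_k}\nabla g\cdot\nabla(z_k-\zeta)=0$. Therefore \eqref{energy} gives
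$$
\int_{D_k}\E(z_k(t),\zeta)+\frac12\int_0^t\!\int_{D_k}|\nabla(z_k-\zeta)|^2\le\eps+\frac12\int_M|\nabla(g-\zeta)|^2\le\frac32\,\eps\,,
$$
and \eqref{small} follows.

Suppose that the limit of $z_k$ is zero. In case (B), fix $D\Subset M$ on which $\nabla g\not\equiv0$. Lower semicontinuity in \eqref{small} gives $\int_D|\nabla g|^2\le C\eps$, which is false for small $\eps$.

In case (C), nonparabolicity gives $\int_{D_1}f^2\le C\int_M|\nabla f|^2$ for all compactly supported $f\in H^1(M)$. Applying this to $z_k-\zeta$, we get $g^2\mu(D_1)\le C\eps$, which is again false for small $\eps$. In this case $0\le z_k\le g$ by comparison, so the limit is locally bounded.
\end{proof}

In case (D) we choose $h$ so that the equation for $z$ is, on average, the heat equation. We first recall how Tychonoff solutions arise from parabolic Runge approximation (cf.~\cite{J}).

\begin{lemma}\label{tych}
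For every $\alpha>0$ there is a smooth solution of $\alpha\zeta_t=\Delta\zeta$ on $M\times[0,1]$ with $\zeta(0)=0$ and $\nabla\zeta\not\equiv0$.
\end{lemma}

\begin{proof}
Let $\mathcal V_k$ be the space of solutions in $D_k\times(-\infty,2)$ that vanish for $t\le0$ and have boundary values in $C^\infty_c(\partial D_k\times(0,2))$. We claim that every element of $\mathcal V_{k+1}$ is a limit, in $L^2(D_k\times(0,2))$, of elements of $\mathcal V_{k+2}$.

Let $f\in L^2(D_k\times(0,2))$ be orthogonal to $\mathcal V_{k+2}$, and extend it by zero. Solve $-\alpha\xi_t-\Delta\xi=f$ in $D_{k+2}\times(0,2)$, with zero boundary and final values. Green's formula gives $\partial_\nu\xi=0$ on the lateral boundary. Hence the extension of $\xi$ by zero solves the homogeneous equation in $(M\setminus\overline D_k)\times(0,2)$. By unique continuation \cite{SS}, a solution in a connected cylinder that vanishes in an open subcylinder of the same height is zero. Thus $\xi=0$ outside $\overline D_k$. Integrating by parts, we see that $f$ is orthogonal to $\mathcal V_{k+1}$, which proves the claim.

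Start from an element of $\mathcal V_2$ that is nonzero in $D_1\times(0,1)$, and approximate repeatedly with small summable errors. The limit $\zeta$ is a smooth global solution, which vanishes for $t\le0$ and is nonzero in $D_1\times(0,1)$. If $\nabla\zeta$ vanished for $t\le1$, so would $\zeta_t$ and $\zeta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{non} in case (D)]
Since \eqref{wall} fails, $|\beta(\ell+s)-\beta(\ell)|\le C(1+|s|)$. Since $\omega$ is finite, \eqref{subadd} holds and gives $\gamma(s)\ge s/\omega(1)-1$. It follows that
\begin{equation}\label{coerc}
\E(z,\zeta)\ge c\,(z-\zeta)^2-C\,,
\end{equation}
with $c,C>0$ independent of $h$. It also follows that $\beta(N_i)/N_i\to\alpha\in(0,\infty)$ for some sequence $N_i\to\infty$. Let $\zeta$ be given by Lemma \ref{tych}, and put
$$
\Xi(\ell,s):=\beta(\ell+s)-\beta(\ell)-\alpha s\,.
$$
We claim that, for any numbers $\eps_j>0$, there is a harmonic function $h$ such that
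\begin{equation}\label{homog}
\left|\int_{A_j}\zeta_t\,\Xi(h,z)\right|\le\eps_j\left(1+\|z\|_{H^1(D_j)}^2\right)\qquad\forall j\,,\ \forall t\in[0,1]\,,\ \forall z\in H^1(D_j)\,.
\end{equation}

Fix $j$, and let $z^L$ be the truncation of $z$ at $\pm L$, with $L\ge1$. Replacing $z$ by $z^L$ changes the integral by at most $C_jL^{-1}\|z\|_{L^2(D_j)}^2$, whatever $h$ is. Fix $L=L_j$ with $C_j/L\le\eps_j/3$. Uniformly for $|s|\le L$,
$$
\frac1{N_i}\int_0^{N_i}\Xi(\ell,s)\,d\ell=\frac1{N_i}\int_0^s\left[\beta(N_i+\ell)-\beta(\ell)\right]d\ell-\alpha s\longrightarrow0\,.
$$
Given $\delta>0$, Riemann sums therefore provide levels $\ell_1,\dots,\ell_I$ and smooth functions $F_1,\dots,F_I$ such that, on $[-L,L]$,
$$
|F_i-\Xi(\ell_i,\cdot)|\le\delta\,,\qquad\sum_iF_i=0\,.
$$
Cut $A_j$ into small cells and divide each cell into $I$ parts of equal measure. Let $E_i$ be the union of the $i$-th parts, and put $h_*:=\ell_i$ on $E_i$. As the cells shrink, $\mathbf 1_{E_i}-\mathbf 1_{A_j}/I$ tends to zero weakly in $L^2$. By Rellich's theorem, it tends to zero strongly in $H^1(D_j)^*$. Now
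$$
\int_{A_j}\zeta_t\,\Xi(h_*,z^L)=\sum_i\int_{D_j}\left(\mathbf 1_{E_i}-\frac{\mathbf 1_{A_j}}I\right)\zeta_t\,F_i(z^L)+O(\delta)\,.
$$
Choosing first $\delta$ and then the cells small, we bound the modulus of this quantity by $\frac{\eps_j}3(1+\|z\|_{H^1(D_j)}^2)$.

To replace $h_*$ by a harmonic function, put
$$
\Theta(x,\ell):=\frac3{\eps_j}\,\|\zeta_t\|_{L^\infty(D_j\times(0,1))}\max_{|s|\le L_j}\left|\Xi(\ell,s)-\Xi(h_*(x),s)\right|\qquad\text{for }x\in A_j\,.
$$
The weight $\kappa:=1+\sup_\ell\Theta(\cdot,\ell)$ is locally bounded. Theorem \ref{approx} with $\eps=1$ gives a harmonic $h$ with $\int_M\Theta(x,h)\le1$. This proves \eqref{homog}.

By \eqref{energy} and the equation for $\zeta$,
$$
\int_{D_k}\E(z_k,\zeta)(t)+\int_0^t\!\int_{D_k}|\nabla(z_k-\zeta)|^2=-\int_0^t\!\int_{D_k}\zeta_t\left[\Xi(h,z_k)-\Xi(h,\zeta)\right].
$$
From \eqref{coerc} and \eqref{homog} we get $X_k\le\sum_{j\le k}\eps_jC_j'\,(1+X_k)$, where the constants $C_j'$ do not depend on $h$ or $k$. Given $\eps\in(0,1/2)$, choose the $\eps_j$ so that $\sum_j\eps_jC_j'\le\eps$. Then \eqref{small} holds.

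If the limit of $z_k$ were zero, we would have $\int_0^1\!\int_M|\nabla\zeta|^2\le5\eps$. This is false for small $\eps$, because $\zeta$ does not depend on $\eps$. The proofs of Theorems \ref{non} and \ref{main} are complete.
\end{proof}

\end{document}
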